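\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\lek}{\trianglelefteq}
\newcommand{\gek}{\trianglerighteq}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\psd}{rank_{psd}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\avg}{avg}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Polynomial-size semidefinite lifts of the convex hull of rotation matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the convex hull of $SO(n)$ is the projection of a spectrahedron of size polynomial in $n$. This answers a question of Saunderson, Parrilo and Willsky, who gave a description of size $2^{n-1}$ and proved that exponential size is necessary if one either forbids extra variables or requires equivariance. Our lift is exact. More generally, every orbitope in a polar representation of a connected compact Lie group has a semidefinite lift of size polynomial in the dimension of the representation.
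\end{abstract}

\section{Introduction}

Let $SO(n)$ and $SO^-(n)$ be the sets of $n\times n$ orthogonal matrices with determinant $1$ and $-1$. Convex relaxations of optimization problems over rotations lead to the convex hull of $SO(n)$ and to its polar $SO(n)^\circ$. Saunderson, Parrilo and Willsky \cite{SPW} proved that both are spectrahedra, and that for $n\ge3$
\begin{equation}\label{eq:spw}
\conv SO(n)=\{X\in\R^{n\times n}:\ \|X\|_{\rm op}\le1,\ \ \ip{X,Y}\le n-2\ \text{ for all }Y\in SO^-(n)\}.
\end{equation}
The norm constraint is a linear matrix inequality of size $2n$. The remaining constraints record the sign of the determinant, and in \cite{SPW} they become a linear matrix inequality of size $2^{n-1}$.

\paragraph{PSD lifts}
A \emph{PSD lift of size $r$} of a convex set expresses it as a linear image of an affine slice of the cone of $r\times r$ positive semidefinite matrices. It is shown in \cite{SPW} that $\conv SO(n)$ has a PSD lift of size $2^{n-1}$. It is also shown there that spectrahedral representations, and lifts equivariant under $S(O(n)\times O(n))$, must have exponential size. That paper ends by asking whether there is a PSD lift of polynomial size.

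\paragraph{Main contribution}
We prove that there is. Requiring equivariance therefore increases the size of a lift of this orbitope from polynomial to exponential.

\paragraph{Main proof technique}
The inequalities in \eqref{eq:spw} say that $X\in SO(n)$ and $Y\in SO^-(n)$ are at Frobenius distance at least $2$. We need a small positive semidefinite factorization that certifies this. A randomly rotated Schur complement maps orthogonal matrices of order $n$ to orthogonal matrices of order $n^{9/10}$. It preserves determinants, and it nearly preserves the distance between nearby pairs. Distant pairs are discarded by a cutoff built from walks on an expander. Recursion then gives an approximate certificate of polynomial size. The cutoff vanishes on the pairs at distance exactly $2$, which lets us use it a second time to remove the error.

\subsection{Statement of results}

\begin{theorem}\label{thm:main}
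There is an absolute constant $c$ such that, for every $n\ge3$, both $\conv SO(n)$ and $SO(n)^\circ$ have PSD lifts of size at most $n^c$.
\end{theorem}

An \emph{orbitope} is the convex hull of an orbit of a compact group acting linearly. An orthogonal representation is \emph{polar} if some subspace meets every orbit, and does so orthogonally. The action of $SO(n)\times SO(n)$ on $\R^{n\times n}$ is an example.

\begin{theorem}\label{thm:polar}
There is an absolute constant $c'$ such that every orbitope in a polar representation of dimension $d\ge2$ of a connected compact Lie group has a PSD lift of size at most $d^{c'}$.
\end{theorem}

These are existence theorems. The proof uses the probabilistic method, and the exponents it gives are far too large for computation.

\subsection{Related work}

Orbitopes were studied systematically by Sanyal, Sottile and Sturmfels \cite{SSS}. Kobert and Scheiderer \cite{KS} extended the spectrahedral representations of \cite{SPW} to all polar orbitopes, with matrices that are in general exponentially large. Ramachandran, Shu and Wang \cite{RSW} gave efficient algorithms for some constrained problems over $SO(n)$ that bypass the exponential description. We know of no earlier lift of $\conv SO(n)$ of subexponential size. The equivariant lower bound in \cite{SPW} comes from a bound for the parity polytope \cite{FSP}, which does have a small non-equivariant lift \cite{CK}. Parity constraints are not always so benign: a recent preprint \cite{OAI} shows that PSD lifts of the perfect matching polytope have exponential size.

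We use the correspondence between lifts and factorizations of Gouveia, Parrilo and Thomas \cite{GPT}, and are guided by its interpretation in terms of communication protocols \cite{FMPTW}. Hrube\v{s} \cite{Hr} showed that a small circuit for a Boolean function gives a small certificate that its zeros and ones are at \emph{some} positive distance. Here the sets are continuous and we need the sharp distance. The Schur complement map, and the fact that it preserves Haar measure, appear in work of Neretin \cite{Ne}. We use it as a nonlinear analogue of the Johnson--Lindenstrauss map. Error reduction by expander walks goes back to Ajtai, Koml\'os and Szemer\'edi \cite{AKS}.

\subsection{Notation}

We write $\ip{A,B}=\tr(A^\top B)$, and $\|\cdot\|$ for the Euclidean or Frobenius norm. The letter $C$ denotes an absolute constant that may change from line to line. Constants implied by $O(\cdot)$ are also absolute.

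\subsection{Outline}

Section~\ref{sec:kernels} sets up rules for combining factorizations. Section~\ref{sec:main} proves Theorem~\ref{thm:main} from two propositions, which are established in Appendices~\ref{app:cutoff} and~\ref{app:schur}. Section~\ref{sec:polar} proves Theorem~\ref{thm:polar}, with one case deferred to Appendix~\ref{app:skew}.

\section{Basic properties of kernels}\label{sec:kernels}

\subsection{Inequalities with small certificates}

A \emph{kernel} is a real function $F(X,Y)$ on a product of two sets. Its rank is the least $r$ such that $F=\ip{a(X),b(Y)}$ with $a,b$ taking values in $\R^r$. Its \emph{psd rank} $\psd F$ is the least $r$ such that $F=\ip{A(X),B(Y)}$ with $A,B$ taking values in the $r\times r$ positive semidefinite matrices. No regularity of these maps is required.

Both ranks are subadditive and submultiplicative, by direct sums and tensor products. Neither increases if we substitute a function of $X$ for $X$ and a function of $Y$ for $Y$, or extend a kernel by zero from a product subset. Also $\psd(F^2)\le\rank F$ and $\rank F\le(\psd F)^2$.

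Our kernels depend on $n\ge2$. Call a kernel \emph{small} if its rank is $n^{O(1)}$. A matrix of kernels is small if it has polynomially many entries, all small. Write
\[
F\lek G\qquad\text{if}\qquad \psd(G-F)\le n^{O(1)}.
\]
We may add or chain polynomially many such inequalities. We may multiply one by a kernel that is $\gek0$, provided this is nested only a bounded number of times. Where products are nested more deeply we count sizes explicitly. We use the following rules freely.
\begin{enumerate}
\item[(R1)] A positive semidefinite quadratic form in polynomially many small kernels is $\gek0$, even if its coefficients depend on $X$ alone or on $Y$ alone. Thus, for small $A,B$, we have $\pm2\ip{A,B}\lek t\|A\|^2+\|B\|^2/t$ for $t>0$. Lagrange's identity gives $\ip{A,B}^2\lek\|A\|^2\|B\|^2$.
\item[(R2)] If $\pm F\lek G$ and $\pm F'\lek G'$, then $\pm FF'\lek GG'$.
\item[(R3)] If $a\lek F\lek b$ for constants $a<b$, and $q$ is a polynomial of bounded degree that is nonnegative on $[a,b]$, then $q(F)\gek0$.
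\end{enumerate}
For (R2), expand $(G-F)(G'\pm F')+(G+F)(G'\mp F')$. Rule (R3) is the Markov--Luk\'acs theorem: $q(x)$ is a sum of squares multiplied by $1$, $x-a$, $b-x$ or $(x-a)(b-x)$.

\begin{lemma}\label{lem:margin}
Let $F=\ip{a(X),b(Y)}$, where $a,b$ take values in $\R^l$ and $\|b\|_\infty\le1$.
\begin{enumerate}
\item[(a)] If $\|a\|_1\le\delta$, then $\psd(\delta\pm F)\le2l+1$.
\item[(b)] Suppose $F\ge\delta$, and the domain of $a$ is partitioned into $J$ classes on each of which $a$ has $\ell_1$-diameter at most $\delta$. Then $\psd F\le J(2l+2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), write $\delta+F=(\delta-\|a\|_1)+\sum_i[a_i^+(1+b_i)+a_i^-(1-b_i)]$, and likewise for $-F$. For (b), fix a point $X_0$ in a class, apply (a) to $a(X)-a(X_0)$, and add the nonnegative function $F(X_0,Y)-\delta$ of $Y$.
\end{proof}

\subsection{Kernels associated with $O(n)$}

For $X,Y\in O(n)$ put
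\[
D=\tfrac12(X-Y),\qquad W=X^\top D=\tfrac12(I-X^\top Y),\qquad M=W^\top W,\qquad S=\tfrac12(W^\top-W).
\]
These matrices are small. The matrix $W$ is normal, $S$ commutes with $M$, and
\[
W=M-S,\qquad I-M=(I-W)^\top(I-W),\qquad S^\top S=M-M^2.
\]
Let $\mu_1,\dots,\mu_n\in[0,1]$ be the eigenvalues of $M$, and define
\[
N=\tr M=\|D\|^2,\qquad T=\tr M^2,\qquad Q=N^2-T=\sum_{a\ne b}\mu_a\mu_b.
\]
Then $0\lek T\lek N\lek n$. If $\det X\ne\det Y$, then $X^\top Y$ has the eigenvalue $-1$, so $T\ge1$ pointwise.

\begin{lemma}\label{lem:basic}
Let $B$ be a small matrix.
\begin{enumerate}
\item[(a)] $\|BW\|^2\lek\|B\|^2$ and $\|BW^\top\|^2\lek\|B\|^2$.
\item[(b)] If $w$ is a nonempty word of bounded length in $W,W^\top$, then $\pm\tr w\lek N$.
\item[(c)] Let $q(x,x')$ be a fixed sum of terms, each a square times a product of some of $x,1-x,x',1-x'$. Then $\sum_{a\ne b}q(\mu_a,\mu_b)\gek0$. In particular $Q\gek0$.
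\item[(d)] If $K$ is small and skew-symmetric, then $2\|KB\|^2\lek\|K\|^2\|B\|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Both differences equal $\|B(I-W)\|^2$.

(b) A single letter has trace $N$. For a longer word, split off one letter and use (R1) and (a).

(c) The matrix $q(M\otimes I,I\otimes M)$ is a sum of matrices $A^\top A$ with $A$ small. If $\Pi$ is the projector onto antisymmetric tensors, the sum in question is $2\tr(\Pi\,q(M\otimes I,I\otimes M))=2\sum\|A\Pi\|^2$.

(d) Sum the identity
\begin{equation}\label{eq:wedge}
\tfrac12\|K\|^2\|v\|^2-\|Kv\|^2=\sum_{i<j<l}(K_{ij}v_l+K_{jl}v_i+K_{li}v_j)^2
\end{equation}
over the columns $v$ of $B$.
\end{proof}

\section{A polynomial-size lift of $\conv SO(n)$}\label{sec:main}

\subsection{Outline of the argument}

From now on kernels are taken on $SO(n)\times SO^-(n)$ unless stated otherwise. Since $n-2-\ip{X,Y}=2(N-1)$, our aim is to prove $N\gek1$. We first treat the kernel
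\[
F^{(n)}_\varepsilon=T-1+\varepsilon(1+N).
\]
We need two constructions. The first, proved in Appendix~\ref{app:cutoff}, is a kernel that is close to $1$ on distant pairs and vanishes whenever $X-Y$ has rank at most one.

\begin{proposition}\label{prop:cutoff}
There are absolute constants $C_0,h_0\ge1$ such that for each $h\ge h_0$ there is a kernel $p$ on $O(n)\times O(n)$ satisfying, uniformly in $h$,
\[
0\lek p\lek1,\qquad (1-p)N\lek C_0h^2,\qquad p\lek C_0(1+N)/h^2,\qquad p\lek C_0Q/h^4.
\]
\end{proposition}

The second, proved in Appendix~\ref{app:schur}, reduces the dimension.

\begin{proposition}\label{prop:reduce}
Let $n$ be sufficiently large, $m=\lfloor n^{9/10}\rfloor$ and $0<\varepsilon\le1$. Then
\[
\psd\big(F^{(n)}_\varepsilon+Cn^{-1/10}(1+N)^6\big)\le n^{O(1)}\psd F^{(m)}_\varepsilon.
\]
\end{proposition}

\subsection{An approximate inequality}

\begin{proposition}\label{prop:approx}
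We have $F^{(n)}_{1/100}\gek0$.
\end{proposition}
\begin{proof}
Let $n$ be large and let $E=Cn^{-1/10}(1+N)^6$ be the error in Proposition~\ref{prop:reduce}. Apply Proposition~\ref{prop:cutoff} with $h=n^{1/200}$ and put $g=1-p$. From $g(1+N)\lek Ch^2$ we get $g^6E\lek Cn^{-1/25}$. Also $0\lek1-g^6\lek6p\lek Cn^{-1/100}(1+N)$. Writing $F=F^{(n)}_\varepsilon$, we have
\[
F=g^6(F+E)+(1-g^6)(F+1)-g^6E-(1-g^6),
\]
and $F+1\gek0$. So there are absolute constants $a,n_0$ such that
\begin{equation}\label{eq:rec}
\psd F^{(n)}_{\varepsilon+n^{-1/200}}\le n^a\psd F^{(m)}_\varepsilon\qquad(n\ge n_0).
\end{equation}
Set $n_1=n$ and $n_{i+1}=\lfloor n_i^{9/10}\rfloor$, stopping at the first $n_j<n_0$. We may take $n_0$ so large that each step at least halves $n_i$ and $\sum_{i<j}n_i^{-1/200}\le1/200$.

In the finitely many dimensions below $n_0$, the kernel $F_{1/200}$ is a polynomial that is at least $1/200$ on a compact set. Its psd rank is therefore bounded, by Lemma~\ref{lem:margin}(b). Iterating \eqref{eq:rec} multiplies this bound by at most $\prod_in_i^a\le n^{10a}$ and raises $\varepsilon$ to at most $1/100$. Finally add a nonnegative multiple of $1+N$.
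\end{proof}

\subsection{The exact inequality}

The next step exploits the fact that the eigenvalues of $M$ in $(0,1)$ occur in pairs. This enters through Lemma~\ref{lem:basic}(d).

\begin{proposition}\label{prop:weighted}
We have $N\gek9/10$ and $N(N-1)\gek Q/20$.
\end{proposition}
\begin{proof}
The first claim follows from Proposition~\ref{prop:approx} and $T\lek N$. Put $\nu_j=\sum_a\mu_a^j(1-\mu_a)$, so that
\[
\nu_1=\|S\|^2=N-T,\qquad\nu_2=\|SW\|^2,\qquad\nu_3=\|SM\|^2,\qquad\nu_4=\|SMW\|^2.
\]
Lemma~\ref{lem:basic}(d), with $B=W$ and $K=S$ or $SM$, gives $2\nu_2\lek\nu_1N$ and $2\nu_4\lek\nu_3N$. Since $x^2(1-x)\le1/6$ on $[0,1]$, Lemma~\ref{lem:basic}(c) gives
\begin{align*}
\nu_1N-\nu_2&=\textstyle\sum_{a\ne b}\mu_a\mu_b(1-\mu_a)\lek Q,\\
\nu_3N-\nu_4&=\textstyle\sum_{a\ne b}\mu_a\mu_b\,\mu_a^2(1-\mu_a)\lek Q/6,\\
\nu_1T-\nu_3&=\textstyle\frac12\sum_{a\ne b}\mu_a\mu_b\big(1-\mu_a\mu_b-(1-\mu_a)(1-\mu_b)\big)\lek Q/2.
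\end{align*}
Hence $\nu_2\lek Q$, $\nu_1N\lek2Q$ and $\nu_4\lek Q/6$. Moreover $\nu_4-\nu_3+\nu_2/4=\|SW(M-I/2)\|^2$. So $\nu_3\lek5Q/12$ and $\nu_1T\lek11Q/12$. Multiplying Proposition~\ref{prop:approx} by $\nu_1$ yields
\[
\tfrac{99}{100}\nu_1\lek\nu_1T+\tfrac1{100}\nu_1N\lek\big(\tfrac{11}{12}+\tfrac1{50}\big)Q.
\]
Thus $\nu_1\lek19Q/20$, and $N(N-1)=Q-\nu_1\gek Q/20$.
\end{proof}

We would like to divide by $N$. Polynomials of bounded degree cannot approximate $1/N$ well enough on $[1,n]$, so we first replace $N$ by a bounded kernel.

\begin{proposition}\label{prop:exact}
We have $N\gek1$.
\end{proposition}
\begin{proof}
Fix a constant $h\ge h_0$ with $h^2\ge6C_0$ and $h^4/(20C_0)-C_0h^2\ge100$. Take $p$ from Proposition~\ref{prop:cutoff}, and set
\[
g=1-p,\qquad y=gN+2p^2,\qquad b=C_0h^2+2.
\]
Since $1+N\lek3N$, we have $p\lek N/2$. Hence $N-y=p(N-2p)\gek0$, and it suffices to prove $y\gek1$. Note that $y\lek b$ and $y\gek\frac9{10}(1-p)+2p^2\gek\frac12$. Expanding,
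\[
y(y-1)=g^2N(N-1)+gpN(4p-1)+4p^4-2p^2.
\]
The first term is $\gek g^2Q/20\gek g^2p\,h^4/(20C_0)$. As $4p-1\gek-g^2$, the second is $\gek-g^2p\,(gN)\gek-C_0h^2g^2p$. Therefore
\[
y(y-1)\gek p\,\big(100(1-p)^2+4p^3-2p\big)\gek0.
\]
The last step is (R3), since the polynomial in parentheses is positive on $[0,1]$.

Let $\eta=1/(2b)$ and $v(x)=\eta-(1+\eta)(1-x/b)^k$, where the constant $k$ is so large that $0\le v\le\eta$ on $[\frac12,b]$. Since $v(0)=-1$, the function $u(x)=(1-(x-1)v(x))/x$ is a polynomial. It is positive on $[\frac12,b]$. By (R3),
\[
y-1=u(y)\,y(y-1)+v(y)\,(y-1)^2\gek0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:exact}, $n-2-\ip{X,Y}=\ip{A(X),B(Y)}$ on $SO(n)\times SO^-(n)$, with positive semidefinite factors of size $r=n^{O(1)}$. Consider the set of $X\in\R^{n\times n}$ for which there is an $r\times r$ symmetric matrix $A$ with
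\[
\begin{bmatrix}I&X\\X^\top&I\end{bmatrix}\succeq0,\qquad A\succeq0,\qquad\ip{X,Y}+\ip{A,B(Y)}=n-2\quad\text{for all }Y\in SO^-(n).
\]
The equations define an affine subspace, so this set has a PSD lift of size $2n+r$. It is convex and contains $SO(n)$. By \eqref{eq:spw} it is contained in $\conv SO(n)$. The statement about $SO(n)^\circ$ follows because a convex body with the origin in its interior and its polar have PSD lifts of the same size \cite{GPT}.
\end{proof}

\section{Polar orbitopes}\label{sec:polar}

One further family of orbitopes involves a parity constraint. Let $\J^\pm(n)$ be the set of skew-symmetric matrices in $O(2n)$ with Pfaffian $\pm1$. Appendix~\ref{app:skew} adapts the preceding argument to prove the following.

\begin{proposition}\label{prop:skew}
For $n\ge3$, the set $\conv\J^+(n)$ and its polar in the space of skew-symmetric matrices have PSD lifts of size $n^{O(1)}$.
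\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:polar}]
We use results of Dadok \cite{Da} and Kostant \cite{Ko}, in the form given in \cite[Sections 1 and 3]{KS}. Up to linear isomorphism, and apart from trivial factors, a polar orbitope is a product of orbitopes $\mathcal O_x\subset\mathfrak p$. Here $\mathfrak k\oplus\mathfrak p$ is a Cartan decomposition of a simple real Lie algebra $\mathfrak g$. If $y^+$ denotes the point of the orbit of $y$ in the closed Weyl chamber, then
\begin{equation}\label{eq:kostant}
\mathcal O_x=\{y\in\mathfrak p:\ \omega_j(y^+)\le\omega_j(x^+)\ \text{ for all }j\},
\end{equation}
where the $\omega_j$ form the basis dual to the simple restricted roots. Sizes of lifts add under products and intersections, so it suffices to treat one inequality in \eqref{eq:kostant}, with $x\neq0$.

By \cite[Section 4]{KS}, $\mathcal O_x$ is a spectrahedron of size bounded in terms of $\mathfrak g$. We may thus discard finitely many $\mathfrak g$, and assume that $\mathfrak g$ is classical. In the standard representation, viewed over $\R$, each $y\in\mathfrak p$ is a symmetric matrix of order $O(\dim\mathfrak p)$. With the exceptions listed below, $\omega_j(y^+)$ is a positive multiple of the sum of a fixed number of the largest eigenvalues of $y$. Sublevel sets of such sums have PSD lifts of linear size \cite[Section 4.2]{BN}.

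The exceptions are the last two weights $\frac12(y_1+\dots+y_{n-1}\pm y_n)$ of a restricted root system of type $D_n$. This type occurs only for $\mathfrak{so}(n,n)$ and $\mathfrak{so}(2n,\mathbb C)$. Up to a positive factor, the two weights are the support functions of $SO(n)$ and $SO^-(n)$ in the first case, and of $\J^+(n)$ and $\J^-(n)$ in the second. Their sublevel sets are therefore linear images of the polars in Theorem~\ref{thm:main} and Proposition~\ref{prop:skew}.
\end{proof}

\section{Summary and open questions}

The convex hull of $SO(n)$, like every polar orbitope, has a PSD lift of polynomial size. We have not determined the optimal exponent. Counting dimensions gives a lower bound linear in $n$, and our upper bound is far from this.

\paragraph{Question} Does $\conv SO(n)$ have an explicit PSD lift of practical size, say $O(n^2)$?

\appendix

\section{The cutoff kernel (proof of Proposition~\ref{prop:cutoff})}\label{app:cutoff}

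In this appendix kernels are on $O(n)\times O(n)$. We first construct a small matrix that plays the role of $D/\|D\|^2$ when $\|D\|$ is large.

\begin{lemma}\label{lem:omega}
For each $h\ge1$ there is a small $n\times n$ matrix $\Omega$ such that, with $z=\ip{\Omega,D}$ and uniformly in $h$,
\[
\pm z\lek1.1,\qquad(1-z)^2N\lek Ch^2,\qquad\|\Omega\|^2\lek C/h^2,\qquad\|\Omega\|^4N\lek C/h^2.
\]
\end{lemma}
\begin{proof}
Let $\beta=(50/49)^{1/4}$ and $h_i=h\beta^i$. Let $\ell=O(\log n)$ be the least positive integer with $h_\ell^2\ge n$.

\emph{Step 1: one test.} Let $s$ be uniform on a multiset of $n^{O(1)}$ matrices in $\{\pm1\}^{n\times n}$ whose entries are unbiased and $4$-wise independent \cite{ABI}. Independently, let $t$ be uniform on $\{1/L,2/L,\dots,1\}$, where $L=n^2$. Put $\xi=\ip{s,D}$ and $a_i=\cos^2(t\xi/h_i)$. Both $a_i$ and $1-a_i$ have psd rank at most $2$. We claim that
\begin{equation}\label{eq:test}
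(\E a_i)N^2\lek\tfrac{15}{16}N^2+3h_i^4.
\end{equation}
For fixed $s$ let $\omega=\E_t\cos(2t\xi/h_i)$. Then $\pm\omega\lek1$ and $\E_ta_i=(1+\omega)/2\lek\frac34+\frac14\omega^2$. Since $|\xi|\le L$, summing a geometric series gives $|\omega\xi|\le\pi h_i/2$. Hence $3-\omega^2\xi^2/h_i^2\ge\frac12$ pointwise.

This last kernel is a sum of polynomially many products of a function of $\ip{s,X}$ and a function of $\ip{s,Y}$. All of these functions are bounded and Lipschitz with constants $n^{O(1)}$. Cutting the range of $\ip{s,X}$ into polynomially many intervals, Lemma~\ref{lem:margin}(b) gives $\omega^2\xi^2\lek3h_i^2$. Consequently
\[
\omega^2N^2\lek\omega^2(N-\xi^2/3)^2+\tfrac23N\omega^2\xi^2\lek(N-\xi^2/3)^2+2h_i^2N.
\]
Now $\E\xi^2=N$ and $\E\xi^4=3N^2-2\sum D_{jk}^4\lek3N^2$. So
\[
(\E\omega^2)N^2\lek\tfrac23N^2+2h_i^2N\lek\tfrac34N^2+12h_i^4,
\]
which proves \eqref{eq:test}.

\emph{Step 2: a walk of tests.} Let $\mathcal A$ be the Cartesian square of the sample space of $(s,t)$. Each $\alpha\in\mathcal A$ determines $s$, $t$, $\xi$ and $a_i$ through its first component, and $\E$ now denotes the average over $\mathcal A$. Expanders of degree $8$ exist on every square number of vertices \cite[Section 8]{HLW}. A fixed power of one gives a symmetric stochastic matrix $P$ on $\mathcal A$ with $O(1)$ nonzero entries in each row and norm at most $1/100$ on functions of mean zero. Define
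\[
r_\ell(\alpha)=1,\qquad r_{i-1}(\alpha)=a_i(\alpha)\,(Pr_i)(\alpha),\qquad\rho_i=\E r_i,\qquad G_i=\E r_i^2.
\]
We have $1-r_{i-1}=(1-a_i)+a_iP(1-r_i)$. So the psd ranks of $r_i(\alpha)$ and $1-r_i(\alpha)$ grow by a bounded factor at each step. Since $\ell=O(\log n)$, it follows that $0\lek r_i(\alpha)\lek1$. Hence also $\rho_i^2\lek G_i\lek1$.

Write $Pr_i=\rho_i+v$. By (R1), $\E v^2\lek10^{-4}G_i$ and
\[
r_{i-1}^2\lek a_i(\rho_i+v)^2\lek\tfrac{61}{60}a_i\rho_i^2+61v^2.
\]
Average, multiply by $N^2$, and use \eqref{eq:test} to get
\[
G_{i-1}N^2\lek0.96\,G_iN^2+4h_i^4.
\]
We have $G_\ell N^2\lek h_\ell^4$ and $196h_i^4=200h_{i-1}^4$. Downward induction, which only adds certificates, gives $G_iN^2\lek200h_i^4$ for all $i$. As $2N\lek N^2/h_i^2+h_i^2$, we conclude that
\begin{equation}\label{eq:G}
G_iN\lek Ch_i^2\qquad(0\le i\le\ell).
\end{equation}

\emph{Step 3: the matrix $\Omega$.} Round $\ip{s,X}/2$ and $\ip{s,Y}/2$ down to multiples of $\eta=1/(30n\ell)$, and let $\tilde\xi$ be the difference of the rounded values. Put $\phi_i=\sin^2(t\tilde\xi/h_i)/\tilde\xi$, with $\phi_i=0$ when $\tilde\xi=0$. This kernel is constant on each of polynomially many product sets that partition the domain. So it is small, and $\phi_i^2\lek h_i^{-2}$.

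Pointwise, $|\phi_i\xi-(1-a_i)|\le2\eta$. Applying Lemma~\ref{lem:margin}(b) on each of the product sets, as in Step 1, gives $\pm(\phi_i\xi-(1-a_i))\lek3\eta$. Define
\[
\Omega_i=\E\big[\phi_i\,(Pr_i)\,s\big],\qquad\Omega=\sum_{i=1}^\ell\Omega_i.
\]
Because $\rho_i-\rho_{i-1}=\E[(1-a_i)Pr_i]$, the sum telescopes to $z=1-\rho_0+e$, where $\pm e\lek3\eta\ell=1/(10n)$. Thus $\pm z\lek1.1$, and $(1-z)^2N\lek2G_0N+2e^2N\lek Ch^2$ by \eqref{eq:G}.

The entries of $s$ are orthonormal functions on $\mathcal A$. Bessel's inequality, an instance of (R1), gives $\|\Omega_i\|^2\lek\E[\phi_i^2(Pr_i)^2]\lek G_i/h_i^2$. Two applications of the Cauchy--Schwarz inequality with weights $\beta^{-i/2}$ then give
\[
\|\Omega\|^2\lek Ch^{-2}\sum_i\beta^{-3i/2}G_i,\qquad\|\Omega\|^4\lek Ch^{-4}\sum_i\beta^{-5i/2}G_i^2.
\]
The last two claims follow from $G_i\lek1$ and \eqref{eq:G}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cutoff}]
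Let $\zeta=\tr(\Omega^\top D\Omega^\top D)$ and
\[
\gamma=z^2-\zeta=\sum_{i,j,k,l}\Omega_{ij}\Omega_{kl}(D_{ij}D_{kl}-D_{il}D_{kj}),\qquad p=\gamma^2(2-\gamma^2).
\]
By (R1) and Lemma~\ref{lem:basic}(a), $\pm\zeta\lek\|\Omega^\top D\|^2\lek\|\Omega\|^2$. Choose $h_0$ so that $\|\Omega\|^2\lek0.1$. Then $-0.1\lek\gamma\lek1.31$, so $0\lek p\lek1$. Also $p\lek2\gamma^2$.

The squares of the minors $D_{ij}D_{kl}-D_{il}D_{kj}$ sum to $2Q$. Hence $\gamma^2\lek2\|\Omega\|^4Q\lek CQ/h^4$. Next, $z^2\lek\|\Omega\|^2N$ gives $\gamma^2\lek Cz^2+2\zeta^2\lek C(1+N)/h^2$. Finally, $1-p=(1+\gamma)^2(1-\gamma)^2$ and $1-\gamma=(1+z)(1-z)+\zeta$, so
\[
(1-p)N\lek C(1-z)^2N+C\|\Omega\|^4N\lek Ch^2.\qedhere
\]
\end{proof}

\section{Random Schur complements (proof of Proposition~\ref{prop:reduce})}\label{app:schur}

Throughout, $n$ is large, $m=\lfloor n^{9/10}\rfloor$, $k=n-m$ and $\tau=n^{-2/5}$.

\subsection{The Schur complement map}

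Split $X\in O(n)$ into blocks $X_{ij}$, with $X_{11}$ of order $k$. When $\Lambda=(I+X_{11})^{-1}$ exists, define
\[
\Phi(X)=X_{22}-X_{21}\Lambda X_{12},\qquad R(X)=\begin{bmatrix}-\Lambda X_{12}\\I_m\end{bmatrix},\qquad\Gamma(X)=(\Lambda\oplus0)X.
\]

\begin{lemma}\label{lem:schur}
Where defined, $\Phi(X)\in O(m)$ and $\det\Phi(X)=\det X$. Moreover
\begin{align}
W':=\tfrac12\big(I-\Phi(X)^\top\Phi(Y)\big)&=R(X)^\top WR(Y),\label{eq:s1}\\
R(Y)&=R(X)+2\Gamma(X)WR(Y),\label{eq:s2}\\
R(X)R(X)^\top&=I-\Gamma(X)-\Gamma(X)^\top.\label{eq:s3}
\end{align}
\end{lemma}
\begin{proof}
The two blocks of $XR(X)$ are $\Lambda X_{12}$ and $\Phi(X)$. Hence
\[
R(X)^\top R(Y)-(XR(X))^\top YR(Y)=I-\Phi(X)^\top\Phi(Y).
\]
This is \eqref{eq:s1}, and $Y=X$ shows that $\Phi(X)$ is orthogonal. With $P_0=I_k\oplus0$,
\[
\det(I+X_{11})\det\Phi(X)=\det(X+P_0)=\det X\,\det(I+X^\top P_0)=\det X\,\det(I+X_{11}).
\]
The top blocks of $(X+P_0)R(X)$ and $(Y+P_0)R(Y)$ vanish, and so does the bottom block of $R(Y)-R(X)$. So $R(Y)-R(X)=(\Lambda\oplus0)(X-Y)R(Y)$, which is \eqref{eq:s2}. Identity \eqref{eq:s3} follows blockwise from $X_{12}X_{12}^\top=I-X_{11}X_{11}^\top$ and $\Lambda X_{11}=I-\Lambda$.
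\end{proof}

Call $X$ \emph{good} if $\Lambda$ exists, $\|\Gamma(X)\|\le\tau n$ and $|\tr\Gamma(X)|\le\tau n$.

\begin{lemma}\label{lem:good}
A Haar-random element of $SO(n)$, or of $SO^-(n)$, is good with probability at least $1-1/n$.
\end{lemma}
\begin{proof}
The inverses below exist almost surely, because the relevant determinants are nonzero analytic functions on each component. Fix $i<j\le k$, and form the Schur complement $\Phi'\in O(m+2)$ using only the other $k-2$ of the first $k$ coordinates. The principal block of $\Lambda$ on $\{i,j\}$ is $(I+A)^{-1}$, where $A$ is the block of $\Phi'$ on $\{i,j\}$.

Multiplying $X$ on the left by an element of $SO(m+2)$ acting on the remaining coordinates multiplies $\Phi'$ by that element. So $\Phi'$ is Haar distributed on a component. Each entry of $A$ therefore exceeds $\tau/8$ in absolute value with probability at most $2e^{-m\tau^2/128}$, and $m\tau^2\sim n^{1/10}$. By a union bound, with probability at least $1-1/n$ all entries of $\Lambda-I$ are at most $\tau/2$ in absolute value. This suffices, since $\|\Gamma\|=\|\Lambda\|$ and $\tr\Gamma=\tr(I-\Lambda)$.
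\end{proof}

\subsection{Averaging over rotations}

For $\theta=(U,V)\in O(n)^2$ with $\det U=\det V$, put $X_\theta=U^\top XV$. Let $\chi_\theta(X)$ be the indicator that $X_\theta$ is good. When it is, define
\[
\Phi_\theta(X)=\Phi(X_\theta),\qquad R_\theta(X)=VR(X_\theta),\qquad\Gamma_\theta(X)=V\Gamma(X_\theta)V^\top.
\]
Lemma~\ref{lem:schur} holds for these maps, with the same $W$. Abbreviate $\chi=\chi_\theta(X)$, $R=R_\theta(X)$ and $\Gamma=\Gamma_\theta(X)$, and set
\[
W_0=R^\top WR,\qquad\Psi=\|R^\top W\Gamma W\|^2,\qquad Z=(1+N)^6.
\]
Let $\mathcal N\subset O(n)$ be a net of mesh $n^{-C_1}$, for a constant $C_1$ chosen below. We can take $|\mathcal N|\le\exp(n^3)$.

\begin{lemma}\label{lem:moments}
There is a list of $n^{O(1)}$ values of $\theta$ such that, writing $\avg$ for the average over this list, $\avg\chi_\theta(X)\ge1-2/n$ for all $X\in\mathcal N$, and on $\mathcal N\times\mathcal N$
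\begin{align*}
\avg\chi\|W_0\|^2&\lek N+C\tau Z,&\avg\chi\Psi&\lek C\tau^2Z,\\
\avg\chi\|W_0^\top W_0\|^2&\lek T+C\tau Z,&\avg\chi\Psi^2&\lek C\tau^4Z.
\end{align*}
\end{lemma}
\begin{proof}
First let $\theta$ be Haar distributed. Then $X_\theta$ is Haar distributed on the component of $X$, and is independent of $V$.

\emph{Entries of $\Gamma$.} Let $v$ be a uniform unit vector and $1\le j\le6$. For any matrix $B$, the $L^j$ norm of $v^\top Bv$ is at most $C(|\tr B|+\|B\|)/n$. To see this, write $v$ as a Gaussian vector divided by its length, which is independent of $v$, and use the equivalence of moments of Gaussian quadratic forms.

Now condition on a good $X_\theta$ and put $B=\Gamma(X_\theta)$. The entries of $\Gamma$ are $v_a^\top Bv_b$ for a random orthonormal frame $(v_a)$. The diagonal entries have $L^j$ norm at most $C\tau$. For $a\ne b$, the vector $v_a$ is uniform on the unit sphere of $v_b^\perp$ given $v_b$. So the $L^j$ norm of $v_a^\top Bv_b$ is at most $Cn^{-1/2}$ times that of $(v_b^\top B^\top Bv_b)^{1/2}$, which is again at most $C\tau$.

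\emph{Moments of $\Gamma$.} The tensor $\E[\chi\Gamma^{\otimes j}]$ is invariant under $O(n)$. By the first fundamental theorem of invariant theory \cite[Chapter 5]{GW}, it equals $\sum_\sigma c_\sigma\delta_\sigma$. Here $\sigma$ runs over the pairings of the $2j$ indices, and $\delta_\sigma$ is the corresponding product of Kronecker deltas. Giving the $j$ pairs of $\sigma$ distinct index values isolates $c_\sigma$. Hence $|c_\sigma|\le C\tau^j$, by H\"older's inequality.

\emph{The four inequalities.} With $H=RR^\top=I-\Gamma-\Gamma^\top$,
\[
\|W_0\|^2=\tr(W^\top HWH),\quad\|W_0^\top W_0\|^2=\tr\big((W^\top HWH)^2\big),\quad\Psi=\tr(HW\Gamma WW^\top\Gamma^\top W^\top).
\]
Expand these and $\Psi^2$ in $\Gamma$. Each term has $j\le6$ factors $\Gamma$ or $\Gamma^\top$. Within each trace, cyclically consecutive factors are separated by a nonempty word in $W,W^\top$. The terms with $j=0$ are $N$ and $T$. Every term of $\Psi$ has $j\ge2$, and every term of $\Psi^2$ has $j\ge4$.

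Contracting a term with $\delta_\sigma$ gives a product of at most $j$ traces of nonempty words in $W,W^\top$. By Lemma~\ref{lem:basic}(b) and (R2), this product and its negative are $\lek Z$. This proves the four inequalities with $\E$ in place of $\avg$.

\emph{Sampling.} For $0\le j\le6$, the entries of $\chi\Gamma^{\otimes j}$ are bounded by $n^6$. Fix a large constant $C_2$. By Hoeffding's inequality and a union bound over $\mathcal N$, there are $n^{O(1)}$ samples of $\theta$ whose averages match all these expectations to within $n^{-C_2}$, for every $X\in\mathcal N$. The case $j=0$ and Lemma~\ref{lem:good} give the claim about $\chi$. Each of the four kernels changes by a combination of polynomially many monomials of bounded degree in the entries of $X$ and $Y$. The coefficients depend only on $X$ and have size at most $n^{O(1)-C_2}$. For large $C_2$, Lemma~\ref{lem:margin}(a) shows that the change and its negative are $\lek\tau^4$.
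\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
We first work with $X,Y\in\mathcal N$. Fix $\theta$ in the list and restrict to the product set where $\chi_\theta(X)=\chi_\theta(Y)=1$. Let $W',N',T'$ be the kernels $W,N,T$ of the pair $(\Phi_\theta(X),\Phi_\theta(Y))\in SO(m)\times SO^-(m)$. By \eqref{eq:s1} and \eqref{eq:s2},
\[
W'=W_0+\Xi,\qquad\Xi=2R^\top W\Gamma WR_\theta(Y).
\]
By \eqref{eq:s3}, $R_\theta(Y)R_\theta(Y)^\top\preceq\kappa I$, where $\kappa=1+2\tau n\le3n^{3/5}$. So $\|\Xi\|^2\lek4\kappa\Psi$ by (R1). Also
\[
W'^\top W'-W_0^\top W_0=W'^\top\Xi+\Xi^\top W'-\Xi^\top\Xi.
\]
By Lemma~\ref{lem:basic}(a), the squared norm of this matrix is $\lek6\|\Xi\|^2+3\|\Xi\|^4$. With $\eta=n^{-1/10}$ we obtain
\[
N'\lek(1+\eta)\|W_0\|^2+C\kappa\Psi/\eta,\qquad T'\lek(1+\eta)\|W_0^\top W_0\|^2+C(\kappa\Psi+\kappa^2\Psi^2)/\eta.
\]
The right-hand sides are defined, and are $\gek0$, whenever $\chi_\theta(X)=1$. Write $\chi'=\chi_\theta(Y)$. Since $\kappa\tau^2\le3\eta^2$, Lemma~\ref{lem:moments} gives
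\[
\avg\chi\chi'N'\lek N+C\eta Z,\qquad\avg\chi\chi'T'\lek T+C\eta Z.
\]
Moreover $\chi\chi'=(1-\chi)(1-\chi')+\chi+\chi'-1$, so $\avg\chi\chi'\gek1-4/n$. Therefore
\[
\avg\chi\chi'\,F_\varepsilon^{(m)}\big(\Phi_\theta(X),\Phi_\theta(Y)\big)\lek F_\varepsilon^{(n)}+C\eta Z.
\]
The left-hand side has psd rank at most $n^{O(1)}\psd F^{(m)}_\varepsilon$. This proves the proposition on the net.

To finish, write $F_\varepsilon^{(n)}+C\eta Z=\ip{a(X),b(Y)}$. Here $a,b$ are polynomial maps of bounded degree with polynomially many entries and polynomially bounded coefficients. Round $X,Y$ to the nearest net points $X_0,Y_0$, which lie in the same components as $X,Y$. The kernel changes by
\[
\ip{a(X)-a(X_0),b(Y)}+\ip{a(X_0),b(Y)-b(Y_0)}.
\]
If $C_1$ is large, Lemma~\ref{lem:margin}(a), used once in each variable, shows that this change and its negative are $\lek1/n$. We absorb this into $C\eta Z$.
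\end{proof}

\section{The Pfaffian case (proof of Proposition~\ref{prop:skew})}\label{app:skew}

Take $X\in\J^+(n)$ and $Y\in\J^-(n)$, and define $D,W,M,S$ as before. Now $D$ is skew-symmetric, $M$ commutes with $X$, and $S$ anticommutes with $X$. The multiplicities of the eigenvalues of $M$ are even. Halve them to obtain $\mu_1,\dots,\mu_n$, and put $N=\frac12\tr M$, $T=\frac12\tr M^2$ and $Q=N^2-T$. Formula \eqref{eq:kostant} gives
\[
\conv\J^+(n)=\{X=-X^\top:\ \|X\|_{\rm op}\le1,\ \ \ip{X,Y}\le2n-4\ \text{ for all }Y\in\J^-(n)\}.
\]
Since $2n-4-\ip{X,Y}=4(N-1)$, it again suffices to prove $N\gek1$. Section~\ref{sec:main} applies once we have re-established its four inputs.

\paragraph{The pointwise bound}
Let $K\in O(2k)$ be skew-symmetric, let $\iota$ be the inclusion of the first $2k$ coordinates, and let $X_{11}=\iota^\top X\iota$. Compute the Pfaffian of $\left[\begin{smallmatrix}X&\iota\\-\iota^\top&-K\end{smallmatrix}\right]$ by eliminating either diagonal block. This gives
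\begin{equation}\label{eq:pf}
\Pf K\,\Pf\big(X+(K\oplus0)\big)=\Pf X\,\Pf(K+X_{11}).
\end{equation}
Taking $K=Y$ shows that $X+Y$ is singular. So $M$ has the eigenvalue $1$, and $T\ge1$ pointwise.

\paragraph{Lemma~\ref{lem:basic}(c) and (d)}
In (c), let $\Pi$ project onto the exterior square of the $\sqrt{-1}$-eigenspace of $X$. This projector depends only on $X$, so the proof is unchanged.

For (d), identify $\R^{2n}$ isometrically with $\mathbb C^n$ so that $X$ is multiplication by $\sqrt{-1}$. A skew-symmetric $K$ that anticommutes with $X$ acts as $v\mapsto K_0\bar v$, where $K_0$ is complex skew-symmetric and $\|K_0\|^2=\frac12\|K\|^2$. Identity \eqref{eq:wedge} holds for $K_0$, with $K_0\bar v$ on the left and squared moduli on the right. Hence $4\|KB\|^2\lek\|K\|^2\|B\|^2$. For $K=S$ and $K=SM$ this gives $2\nu_2\lek\nu_1N$ and $2\nu_4\lek\nu_3N$, as needed in Proposition~\ref{prop:weighted}.

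\paragraph{Proposition~\ref{prop:cutoff}}
Apply Lemma~\ref{lem:omega} in dimension $2n$, and replace $\Omega$ by its skew-symmetric part. This preserves $z$ and all four bounds. Use
\[
\gamma=z^2-2\zeta=\sum_{i,j,k,l}\Omega_{ij}\Omega_{kl}(D_{ij}D_{kl}-D_{ik}D_{jl}+D_{il}D_{jk}).
\]
The squares of the expressions in parentheses sum to $3\|D\|^4-6\tr M^2=12Q$. The rest of the proof is the same.

\paragraph{Proposition~\ref{prop:reduce}}
Let $J_0$ be the direct sum of $k=n-m$ copies of $\left[\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right]$. Define $\Phi,R,\Gamma$ by applying the earlier definitions to $(J_0^\top\oplus I)X$. This does not change $W$, so \eqref{eq:s1}--\eqref{eq:s3} still hold. The matrix
\[
\Phi(X)=X_{22}+X_{12}^\top(J_0+X_{11})^{-1}X_{12}
\]
is orthogonal and skew-symmetric, and $\Pf\Phi(X)=\Pf X$ by \eqref{eq:pf}. Also $\tr(X\Gamma(X))=-\tr(J_0+X_{11})^{-1}=0$.

In Lemma~\ref{lem:good}, take $X$ uniform on $\J^\pm(n)$, and omit two coordinate planes in place of two coordinates. Equivariance under conjugation shows that $\Phi'$ is uniform on $\J^\pm(m+2)$. Its diagonal vanishes, and its other entries are coordinates of uniform unit vectors in $\R^{2m+3}$. So the same union bound applies, with $\tau/8$ replaced by a smaller multiple of $\tau$.

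In Lemma~\ref{lem:moments}, use $\theta=(V,V)$ with $V\in SO(2n)$. The law of $(\chi,\Gamma)$ is invariant under conjugation by the centralizer $U(n)$ of $X$. Thus $\Gamma$ is a random $U(n)$-conjugate of a matrix $B$ with $\|B\|,|\tr B|\le\tau n$ and $\tr(XB)=0$. Work in an orthonormal basis $e_1,Xe_1,\dots,e_n,Xe_n$. Entries of $\Gamma$ within one complex line are distributed as $v^\top Bv$ or $\pm v^\top BXv$. For the other entries, the first vector is uniform on a sphere of codimension two, given the second. All entries therefore have $L^j$ norm at most $C\tau$, as before.

The invariant tensors of $U(n)$ are spanned by pairings in which each pair carries either $I$ or $X$ \cite[Chapter 5]{GW}. A coefficient is isolated by assigning distinct complex lines to the pairs, using $(e_a,e_a)$ for $I$ and $(e_a,Xe_a)$ for $X$. So the coefficients are again at most $C\tau^j$ in absolute value. Contraction now produces traces of words in $W,W^\top,X$ containing at least one $W$ or $W^\top$. If there is exactly one, the trace is $\pm2N$ or $\pm\tr D=0$. Otherwise the proof of Lemma~\ref{lem:basic}(b) bounds it by $2N$. The remaining steps of Appendix~\ref{app:schur} change only in their absolute constants. \qed

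\end{document}
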